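# A closed manifold with Anosov geodesic flow and no metric of nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed Riemannian manifold with Anosov geodesic flow whose fundamental group does not embed in the fundamental group of any closed nonpositively curved manifold. This disproves the conjecture that every closed manifold with an Anosov geodesic flow carries a metric of negative curvature. The main tools are a Finsler filling theorem for hyperbolic 3-manifolds with geodesic boundary, and a procedure that converts the resulting Finsler metrics into Riemannian metrics in higher dimension.

## 1. Introduction

Closed negatively curved manifolds have Anosov geodesic flows. Klingenberg [K] showed that a closed manifold with Anosov geodesic flow has no conjugate points and shares many properties of negatively curved manifolds. Whether it must *admit* a negatively curved metric is a question usually attributed to him. The affirmative answer is recorded as a conjecture in [BM, §4.1].

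Ivanov and Kapovitch [IK] ask the parallel question: does a closed manifold without conjugate points admit a nonpositively curved metric? They, and earlier Croke and Schroeder [CS], showed that its abelian subgroups and centralizers behave as in nonpositive curvature. The best negative result is the recent example of OpenAI [OA], a graph manifold without conjugate points that has no nonpositively curved metric. Its obstruction is the flat torus theorem. Its fundamental group contains $\mathbb Z^2$, so it has no Anosov metric, and the Anosov conjecture remained open.

**Theorem 1.** *There are a closed connected smooth Riemannian manifold $M$ with Anosov geodesic flow and a nontrivial subgroup $\Delta<\pi_1M$ with the following property. Every homomorphism from $\Delta$ to the fundamental group of a closed nonpositively curved Riemannian manifold, of any dimension, is trivial.*

*In particular, no finite cover of $M$ is homotopy equivalent to a closed manifold of nonpositive curvature.*

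Thus the question of [IK] has a negative answer even for an open set of metrics, on a manifold whose fundamental group contains no $\mathbb Z^2$. The dimension of $M$ is large, and we do not estimate it.

All Finsler metrics below are smooth, strongly convex and reversible. Write $I$ for the index form. Call a compact Finsler manifold **stable** if its boundary is strictly convex and there is $c>0$ such that
$$I(J)\ge c\int|J|^2 \tag{1.1}$$
for every unit-speed geodesic segment and every normal field $J$ vanishing at its ends.

**Theorem 2.** *For every $r>0$ there is $R_0$ with the following property. Let $N$ be a compact connected orientable hyperbolic 3-manifold whose boundary is totally geodesic and has an embedded collar of width $r$. Suppose that all boundary components are isometric to a surface $\Sigma$ of injectivity radius at least $R_0$. Let $\widehat N$ be obtained by coning off each boundary component.*

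*Then $\widehat N$ is homotopy equivalent to a stable Finsler manifold that is Riemannian outside a compact subset of a parallelizable open set.*

Section 2 makes stable manifolds Riemannian and closes them up. Section 3 chooses $N$ so that a spectral obstruction applies. Sections 4–6 prove Theorem 2 by replacing each cone with a convex body in a specially constructed normed space.

The obstruction is Garland's method [G] in the nonlinear form of Wang [W] and Izeki–Nayatani [IN]. Coning off geodesic boundary is due to Mosher–Sageev [MS]. Concave families of cometrics are also used in [OA]. Anosov extensions across spherical boundaries were constructed in [CEG].

### Results used

Besides standard comparison geometry and Nash's embedding and perturbation theorems [N], we use the following.

* **Eberlein [E].** A closed manifold without conjugate points has Anosov geodesic flow if no nonzero normal Jacobi field is bounded on $\mathbb R$.
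* **Bartels–Lück [BL].** A torsion-free group acting properly and cocompactly on a finite-dimensional CAT(0) space has trivial Whitehead group.
* **Ontaneda [O].** Let $(P,h)$ be a closed connected Riemannian manifold with $\mathrm{Wh}(\pi_1P)=0$. For arbitrarily large $T$ there is a compact negatively curved manifold with boundary $P\sqcup P$ whose boundary collars are $([T,T+1)\times P,\ dt^2+e^{2t}h)$. This is the construction of [O, 8.5.1 and §11], applied to $P\times[0,1]$ and stopped before cusps are attached. See [NP, FS] for other uses of it.
* **Random covers.** For a uniformly random homomorphism from a closed orientable hyperbolic surface group to $S_n$, the standard representation converges strongly in probability to the regular representation [MPH]. The numbers of cycles of bounded length of finitely many primitive elements, pairwise nonconjugate up to inversion, converge to independent Poisson variables [PZ].

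The letters $c,C$ denote positive constants that may change. Other notation is local to each section, except that Sections 5 and 6 share theirs.

## 2. Stable manifolds

We begin with three elementary facts.

First, subtracting an extension of the endpoint values turns (1.1) into
$$I(J)\ge c\int|J|^2-C\sum_{\rm ends}|J|^2 \tag{2.1}$$
for all normal fields $J$. For short segments this is the Poincaré inequality.

Second, if $\sum\chi_i^2=1$, then $I(J)=\sum I(\chi_iJ)-\int\sum\dot\chi_i^2|J|^2$. So it suffices to check (1.1) on segments of length at most some $T(c)$, at the cost of halving $c$. In particular, stability is open in the $C^\infty$ topology.

Third, strict convexity of $\{\Psi\le0\}$ means that $\ddot\Psi>0$ along geodesics whenever $\Psi=\dot\Psi=0$. Then $e^{C\Psi}-1$ is strictly convex near the boundary. Regularized maxima of such functions round corners and preserve strict convexity.

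**Lemma 2.1.** *Let $K$ be stable, with energy Lagrangian $L_0$ and an outward collar coordinate $u\le0$. Let $L_s$, $0\le s\le1$, be a smooth family of Finsler energies on the collar. Suppose that on unit vectors*
$$|\partial_s^2L|+|d\,\partial_sL|^2\le C\,\partial_sL,$$
*and that $\partial_sL>0$ on those tangent to $\partial K$.*

*Then there is a smooth convex function $S$, with $S=0$ on $(-\infty,-1]$ and $S(0)=1$, such that $L_{S(u/\mu)}$ is stable for all small $\mu>0$.*

*Proof.* Choose $S$ with $-e^{-\Lambda S}$ convex, so that $S''\ge\Lambda S'^2$. Put $s(u)=S(u/\mu)$. The geodesic equation gives
$$\ddot u\ge(1+s')(c-C|\dot u|).$$
For small $s$ this uses the convexity of the original boundary, and otherwise it uses $s'\ge s/\mu$. Hence the new boundary is strictly convex. Moreover, a geodesic segment meets $\{u>-\mu\}$ only in initial and final intervals of length $O(\sqrt\mu)$.

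On such an interval use coordinates that include $u$, and put $\sigma=du(J)$. The terms of the Hessian of the energy that involve derivatives of $s$ are
$$s''\partial_sL\,\sigma^2+s'^2\partial_s^2L\,\sigma^2+2s'\sigma\,d\partial_sL(J,\dot J).$$
For $\Lambda$ large, the whole Hessian is therefore at least $c|\dot J|^2-C|J|^2$, uniformly in $\mu$. Since $J$ vanishes at one end, the interval contributes at least $c\int|J|^2$, plus $c\mu^{-1/2}|J|^2$ evaluated at its other end. Apply (2.1) to the rest of the segment. ∎

**Proposition 2.2.** *Let $K$ be a stable Finsler manifold that is Riemannian outside a compact subset of a parallelizable open set $U$. Then the product of $K$ with some disc of dimension at least 3, with corners rounded, has a stable Riemannian metric.*

*Proof.* Apply Lemma 2.1 to $e^{Cs}((1-\chi(s))L_0+\chi(s)L_{\rm Riem})$, where $\chi$ is a cutoff rising from 0 to 1. We may thus assume that the metric is also Riemannian near $\partial K$.

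*A concave family of cometrics.* Let $h(x,p)$ be the squared dual norm. Choose a Riemannian cometric $Q_0(p)=|p|^2$ equal to $h$ outside a compact subset of $U\cap\operatorname{int}K$. Identify its unit spheres over $U$ by an orthonormal frame. For a unit covector $u$ put
$$A_u(p)=\big(d_u\sqrt h\,(p)\big)^2+\lambda(x)\big(|p|^2-\langle u,p\rangle^2\big).$$
Here $0<\lambda\le1$ is a small constant near the closure of $\{h\ne Q_0\}$, and equals 1 outside a larger compact subset of $U\cap\operatorname{int}K$. Each $A_u$ is positive definite and extends by $Q_0$ to $K$.

Where $\lambda$ is small, strong convexity shows that $u\mapsto A_u(p)$ has maximum $h(p)$, attained nondegenerately and only at $\pm p/|p|$. By Laplace's method,
$$\varepsilon|p|^2\log\operatorname{avg}_u\exp\big(A_u(p)/\varepsilon|p|^2\big)\longrightarrow h(p)$$
smoothly there as $\varepsilon\to0$. Where $h=Q_0$, the error is $|p|^2$ times a uniformly small function of $x$. After subtracting a term $e(x)|p|^2$, with $e\to0$ uniformly and $e=0$ near $\partial K$, the convergence is smooth everywhere. To any prescribed order of differentiability, we may replace the average by an average over $m\le\varepsilon^{-C}$ points $u_j$.

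For $r$ in the open probability simplex put
$$Q(x,r)=\sum r_jA_{u_j}-\Big(e+\varepsilon\sum r_j\log(mr_j)\Big)Q_0 .$$
This is positive definite because $\varepsilon\log m\to0$, and it is strongly concave in $r$. The function $\max_rQ(x,r)(p)$ is exactly our approximation of $h$. By openness of stability we may rename it $h$.

Let $r^*(x,p)$ be the maximizer. For small $c$, the strongly convex disc $\Omega=\{\prod r_j\ge c\}$ contains all maximizers in its interior, and the outward derivative of $Q$ on $\partial\Omega$ is negative definite. Give $K\times\Omega$ the metric
$$\tau^2|dr|^2+G(x,r),\qquad G=Q^{-1}.$$

*Convexity.* Geodesics satisfy
$$\tau^2\ddot r=-\tfrac12\nabla_rQ(p), \tag{2.2}$$
so the face $K\times\partial\Omega$ is strictly convex. Near $\partial K$ the metric is $\tau^2|dr|^2+\phi(r)^2g$ with $\phi$ strictly convex. Let $\Psi$ be a strictly convex defining function of $\partial K$, and replace the other face by $\Psi+\varepsilon'\phi=0$, with $\varepsilon'$ small. Along a tangent geodesic, the only mixed term in the second derivative is $-2\dot\phi\dot\Psi/\phi=2\varepsilon'\dot\phi^2/\phi\ge0$. So this face is strictly convex too. Round the corner.

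*The index inequality.* Write $J=(\xi,\varrho)$. Since $G(v)=\max_p(2p(v)-Q(p))$, the Hessian of $G$ in $(r,v)$ is
$$-Q_{rr}(p)(\varrho,\varrho)+2\,G\big(\dot\xi-Q_r(\varrho)p\big).$$
Hence, uniformly in $\tau$,
$$I(J)\ge c\int\big(\tau^2|\dot\varrho|^2+|p|^2|\varrho|^2+|\dot\xi|^2\big)-C\int|\xi|^2 . \tag{2.3}$$
This proves (1.1) for short segments.

Now take $\tau\to0$ and segments whose lengths are bounded below and at most $T$. We have $\dot p=O(|p|^2)$, so $r^*$ is uniformly Lipschitz in time. Multiplying (2.2) by $r-r^*$ and integrating gives
$$\tau^2\int|\dot r|^2+c\int|p|^2|r-r^*|^2=O(\tau).$$
Thus $Q(p)\to1$ and $r-r^*\to0$ in measure. A subsequence of $(x,p)$ converges uniformly to a unit-speed geodesic of $h$.

Take normal fields vanishing at the ends, with $\int|J|^2=1$ and $I(J)$ bounded above. By (2.3), $\xi$ is bounded in $H^1$ and $\varrho$ in $L^2$. So $\tau\varrho\to0$. A weak limit $\xi_\infty$ is therefore normal, and its $L^2$ norm is bounded below independently of $T$.

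We have $G(x,r)(v)\ge F(x,v)^2$, where $F$ is the Finsler norm, with equality at $r=r^*$. At these points the Hessians satisfy the same inequality. Lower semicontinuity now gives $\liminf I(J)\ge I(\xi_\infty)\ge c$, with $c$ independent of $T$. The second fact above finishes the proof. ∎

**Proposition 2.3.** *Let $K$ be a connected stable Riemannian manifold with connected boundary and $\mathrm{Wh}(\pi_1\partial K)=0$. Then $\pi_1K$ embeds in the fundamental group of a closed manifold with Anosov geodesic flow.*

*Proof.* Write the collar metric as $du^2+g_u$ and apply Lemma 2.1 to $du^2+e^{Cs}((1-\chi(s))g_u+\chi(s)g_0)$. Near the boundary the metric becomes $du^2+\phi(u)^2g_0$, with $\phi''>0$ and $\phi'$ so large that the curvature is negative. Fix the constant $C$ in (2.1) for this metric.

Extend $\phi$ to $u\ge0$ with $\phi''>0$, so that it is a multiple of $e^{\Lambda u}$ for $u\ge\Lambda^{-2}$. The resulting funnel is negatively curved. For large $\Lambda$ its curvature is at most $-\Lambda^2/2$ on $u\ge\Lambda^{-2}$. A geodesic leaving $K$ reaches this region in time $O(1/\Lambda)$ and continues outward. Its first unit of time in the funnel contributes at least $c\Lambda|J|^2$ to the index form, with $J$ evaluated at the exit point. The same holds if $J$ reaches a zero earlier. Choose $c\Lambda>2C$.

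Rescale, truncate the funnel far out, and attach two copies to Ontaneda's manifold. The resulting closed manifold is negatively curved outside the copies of $K$. Summing (2.1) over the visits to these copies proves (1.1) on all of it. In particular there are no conjugate points.

A nonzero bounded normal Jacobi field $J$ would satisfy $\int\dot\chi^2|J|^2=I(\chi J)\ge c\int\chi^2|J|^2$ for every cutoff $\chi$, which is impossible. By Eberlein's criterion the flow is Anosov.

By convexity, every nontrivial class in $\pi_1K$ contains a geodesic loop. Such a loop is essential in a closed manifold without conjugate points. ∎

## 3. The group

**Proposition 3.1.** *For some fixed collar width and every $R_0$, there is $N$ satisfying the hypotheses of Theorem 2 such that $\Gamma=\pi_1\widehat N$ has trivial Whitehead group and contains a subgroup $\Delta$ as in Theorem 1.*

*Proof.* Let $d=100$. Take the compact truncated hyperbolic tetrahedron with all six dihedral angles $\pi/d$. Let $s_0,\dots,s_3$ be the reflections in its hexagonal faces. The orientation-preserving subgroup of the group they generate is
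$$G=\langle a_1,a_2,a_3\mid a_i^d,\ (a_i^{-1}a_j)^d\rangle,\qquad a_i=s_0s_i .$$
It acts cocompactly on a convex domain bounded by the truncation planes. The three truncation planes adjacent to face 0 have stabilizers $\Lambda_{ij}=\langle a_i,a_j\rangle$. These are copies of the $(d,d,d)$ triangle group $\Lambda$. Killing the third generator retracts $G$ onto $\Lambda_{ij}$.

*The surface.* The coset graph $\mathcal G$ of $\Lambda$ with respect to its two generating cyclic subgroups is planar and $d$-regular. It has an orientation with out-degrees at most 3, so its adjacency operator has norm at most $2\sqrt{3d}<0.35d$. The commutator subgroup $\Lambda'$ is a surface group, and $\mathcal G/\Lambda'=K_{d,d}$ has eigenvalues $\pm d$ and $0$.

Take a uniformly random cover of $\mathbb H^2/\Lambda'$ of large degree. By strong convergence, with probability tending to one, all new eigenvalues of the graph have modulus below $0.4d$. In particular the cover is connected. By the Poisson limit, its injectivity radius exceeds $R_0$ with probability bounded away from zero. Fix a cover $\Sigma=\mathbb H^2/H$ with both properties. Every Euclidean-valued function $v$ of mean zero on the vertices of $\mathcal G/H$ then satisfies
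$$\sum_{\{i,j\}\text{ an edge}}|v_i-v_j|^2\ge0.6\,d\sum_i|v_i|^2. \tag{3.1}$$

*The 3-manifold.* Let $G$ act on $(\Lambda/H)^3$ through the three retractions. A point stabilizer maps trivially to $G^{\rm ab}=(\mathbb Z/d)^3$, into which every finite subgroup of $G$ injects. So the stabilizer is torsion-free and defines a compact manifold $N_0$.

The commutator subgroup of $\Lambda_{ij}$ is killed by the other two retractions. Hence all point stabilizers in $\Lambda_{ij}$ are conjugate to $H$, and all boundary components of $N_0$ of these three types are isometric to $\Sigma$. Let $N$ be the double of $N_0$ along the components of the fourth type. It has a boundary collar whose width depends only on the tetrahedron.

In each collar, replace the warping function $\cosh$ by a convex function that continues backwards to zero and is linear near its zero, with a fixed slope. For large $R_0$ the links of the cone points are CAT(1), so $\widehat N$ is locally CAT(0) [BH, II.3.14]. Hence $\Gamma$ is torsion-free and $\mathrm{Wh}(\Gamma)=0$. The doubling surfaces are totally geodesic, hence $\pi_1$-injective.

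One half of $\widehat N$ deformation retracts to the 2-complex $X$ formed by the coned-off lifts of face 0. The image $\Delta$ of $\pi_1X$ in $\Gamma$ contains a surface group, so it is nontrivial. The faces of $X$ are triangles, each edge lies in $d$ of them, and each vertex link is $\mathcal G/H$.

*The obstruction.* Consider a map from $X$ to a closed nonpositively curved manifold. Minimize the sum $E$ of squared edge lengths in the homotopy class of its restriction to the 1-skeleton. At each vertex, the initial vectors $v_i$ of the geodesic edges sum to zero. At a corner spanned by $v_i,v_j$, the opposite side has length at least $|v_i-v_j|$ by comparison. Summing (3.1) over the vertices gives
$$dE\ge0.6\,d\cdot2E .$$
So $E=0$, and the map is trivial on $\pi_1$. ∎

## 4. A norm in which $\Sigma$ has almost convex distance functions

Suppose that $\iota:\Sigma\to V$ is a smooth embedding in a normed space with $\|d\iota(v)\|=|v|$. We regard a covector $p$ with $\|p\|\le1$ as a function on $\Sigma$. For $\xi\in T_x\Sigma$ put
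$$\alpha_p(x)=\sqrt{1-|\nabla p(x)|^2},\qquad m_p(\xi)=\alpha_p(x)|\xi|^2+|\xi\wedge\nabla p(x)|^2 .$$

**Proposition 4.1.** *Let $\kappa>0$, and let $\Sigma$ be a closed hyperbolic surface whose injectivity radius is sufficiently large in terms of $\kappa$. Then there exist*

* *a finite-dimensional space $V$ with a Euclidean norm $|\cdot|$ and a smooth strongly convex norm $\|\cdot\|$,*
* *an embedding $\iota$ with $|d\iota(v)|=\|d\iota(v)\|=|v|$,*
* *a smooth strongly convex body $B$ containing $\iota(\Sigma)$ in its interior, and a number $\alpha_0>0$,*

*with the following properties.*

**(a)** *If $\|p\|\le1$ and $\alpha_p(x)\le\alpha_0$, then $|\operatorname{Hess}p(\xi,\xi)|\le\kappa\,m_p(\xi)$ on $T_x\Sigma$.*

**(b)** *Let $b\in B$, $b\ne\iota(x)$, and let $p$ be the differential of the norm at $\iota(x)-b$. Then $\operatorname{Hess}_x\|\iota(x)-b\|\ge-\kappa\,m_p$.*

**(c)** *Let $x\ne y$, and let $p$ be the differential of the norm at $\iota(x)-\iota(y)$. Then the Hessian of $\|\iota(x)-\iota(y)\|$ on $\Sigma\times\Sigma$ is at least $-\kappa(m_p(\xi)+m_p(\xi'))$. Also $|\alpha_p(x)^2-\alpha_p(y)^2|\le\alpha_0^2/2$.*

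*Proof.* **Step 1: a kernel.** Fix $\eta\ll\kappa^2$ and $r_0$ with $\coth r_0<1+\eta/4$. Let $\vartheta$ be the odd function with $\vartheta'=\mathrm{const}\cdot\chi\operatorname{sech}^2$ and $\vartheta(r_0)=1$. Here $\chi$ is smooth, even, nonincreasing on $[0,\infty)$, and positive exactly on $(-r_0,r_0)$. On $[0,\infty)$, the function $\vartheta$ is concave and $\vartheta\ge\tanh$.

Let $k$ be smooth, equal to 1 on $[0,1]$, strictly decreasing and log-concave on $[1,2)$, and zero afterwards. For $R\gg r_0$ define
$$\psi'(r)=\vartheta(r)k(r/R),\qquad\psi(2R)=0,\qquad\psi_z=\psi(d(z,\cdot)).$$
Assume that the injectivity radius exceeds $10R$. The derivatives of $\psi_z$ are bounded independently of $R$, and $\operatorname{Hess}\psi_z\ge-C/R$.

Let $\iota(x)$ be $\psi_x$ minus its mean. The map $d\iota$ is isometric for the norm $N_\infty(w)=\frac12(\max w-\min w)$ on functions of mean zero. Up to constants, the dual unit ball restricts on $\Sigma$ to the set $\mathcal P$ of averages of the functions $\frac12(\psi_z-\psi_{z'})$.

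**Step 2: property (a).** If $v$ is a unit vector and $d\psi_z(v)$ is close enough to 1, then $v$ is almost radial and the distance to $z$ is at least almost $r_0$. In that case
$$|\operatorname{Hess}\psi_z-(g_\Sigma-v\otimes v)|+|\nabla^3\psi_z(v,v,v)|\le\eta.$$
Without the closeness assumption, the left side is at most $\eta+C(1-d\psi_z(v))$, with $C$ independent of $R$. Apply this to $(z,v)$ and $(z',-v)$, subtract and average. Every $p$ sufficiently $C^3$-close to $\mathcal P$ then satisfies
$$|\operatorname{Hess}p|+|\nabla^3p(v,v,v)|\le2\eta+C(1-dp(v)). \tag{4.1}$$

Suppose also that $|\nabla p|\le1$ everywhere and that $\alpha=\alpha_p(x)$ is small. Let $\gamma$ be the unit-speed geodesic from $x$ with initial direction $v=\nabla p/|\nabla p|$. The function $e(s)=1-dp(\dot\gamma(s))$ is nonnegative, and $e(0)\le\alpha^2$. By (4.1) and Gronwall's inequality, $|e''|\le3\eta$ on an interval about 0 whose size is independent of $R$ and $\alpha$. Taylor's formula at $s=\pm\alpha/\sqrt\eta$ gives
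$$|\operatorname{Hess}p(v,v)|=|e'(0)|\le3\sqrt\eta\,\alpha.$$

The nonnegative function $1-|\nabla p|^2$ has bounded Hessian, so $|\operatorname{Hess}p(v,\cdot)|\le C\alpha$. Finally, $|\operatorname{Hess}p|\le3\eta$ at $x$ by (4.1). These three bounds give (a), with $\alpha_0$ **independent of $R$**. They apply to every isometric embedding whose dual ball is sufficiently $C^3$-close to $\mathcal P$.

**Step 3: the key computation.** Let $G=\int\psi_y\,d\mu(y)$ for a probability measure $\mu$, and suppose $G\ne\psi_x$. Let $z$ maximize $G-\psi_x$, and put $r=d(x,z)$. The maximum is positive, and $\nabla G(z)=\psi'(r)\partial_r$.

We first show that $r\le R$. Write $\psi'=\Theta\circ\psi$. Since $\psi'$ is log-concave, $\Theta$ is concave. It is strictly decreasing on $[\psi(R),0]$. If $r>R$, Jensen's inequality gives the contradiction
$$\psi'(r)=|\nabla G(z)|\le\int\Theta(\psi_y(z))\,d\mu\le\Theta(G(z))<\Theta(\psi(r)).$$
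Hence $r\le R$ and $\psi'(r)\ge\tanh r$.

Let $\tau_s$ be the hyperbolic translation with unit velocity $\xi$ at $x$. For small $s$ it is defined on the ball of radius $3R$ about $x$. We claim that
$$\frac{d^2}{ds^2}\Big|_{s=0}G(\tau_sz)\ge-\frac CR , \tag{4.2}$$
with $C$ independent of $R$. At $z$ the Killing field is $X=\xi_1\partial_r+\xi_2\cosh r\,\partial_r^\perp$, where $\xi_1^2+\xi_2^2=1$. Therefore
$$dG(\nabla_XX)=-\psi'(r)\,\xi_2^2\sinh r\cosh r .$$
Let $e_y$ be the unit radial vector from $y$. Since $0\le\psi'\le1$,
$$\operatorname{Hess}\psi_y(X,X)\ge(X\wedge\nabla\psi_y)^2-\frac CR\langle X,e_y\rangle^2 .$$
If $r\le r_0$, then $X$ is bounded. If $r_0<r\le R$, then $|\nabla G(z)|=1$, so $e_y=\partial_r$ for $\mu$-almost every $y$. In both cases the last term is $O(1/R)$. Jensen's inequality gives
$$\operatorname{Hess}G(X,X)\ge\psi'(r)^2\xi_2^2\cosh^2r-C/R .$$
Adding the two contributions and using $\psi'(r)\ge\tanh r$ proves (4.2).

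**Step 4: smoothing the norm.** Let $\mathcal H$ be the Sobolev space $H^2$ of functions of mean zero. Let $|\cdot|$ be a multiple of $\|(1-\Delta_\Sigma)\,\cdot\,\|_{L^2}$. Using normalized area, put
$$N_q(w)=\frac{c_q}2\big(\|w_+\|_{L^q}+\|w_-\|_{L^q}\big),\qquad\|w\|^2=(1-\varepsilon)N_q(w)^2+\varepsilon|w|^2 .$$
By local homogeneity we can normalize $|\cdot|$ and $c_q$ so that $d\iota$ is exactly isometric for each of these norms. Then $c_q\to1$ as $q\to\infty$.

Fix $u_0>0$, and consider the compact family of functions $w=\psi_x-G$ with $|w|\ge u_0$. Move $x$ along a unit-speed geodesic. The functional $\|w_+\|_{L^q}$ is convex, and its differential is a positive measure of mass at most 1. So its second derivative is at least $-C/R$.

For $w_-$, first compose with an area-preserving flow that equals $\tau_s$ on the ball of radius $2R$. Such a flow is obtained by cutting off the Hamiltonian of $X$, and it does not change the $L^q$ norm. The second derivative is then at least the integral of $\partial_s^2(-w_s\circ\tau_s)$ against a measure of mass at most 1 proportional to $w_-^{q-1}$. As $q\to\infty$, these measures concentrate on the maximizers of $G-\psi_x$. There the integrand is the left side of (4.2).

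The Hilbert term costs at most $C_R\sqrt\varepsilon$. Thus, choosing $R$ large, then $\varepsilon$ small, then any $u_0$, and then $q$ large, we obtain
$$\operatorname{Hess}_x\|\iota(x)-b\|\ge-\kappa\alpha_0/8 \tag{4.3}$$
for all $b$ in the closed convex hull of $\iota(\Sigma)$ with $|\iota(x)-b|\ge u_0$.

By homogeneity, $\|\iota(x)-\iota(y)\|=D(d(x,y))$ for a function $D$ that is constant beyond $4R$. Fix a small $d_0>0$ before choosing $\varepsilon$. For $u_0$ small, (4.3) gives $D''\ge-\kappa\alpha_0/8$ on $[d_0/2,\infty)$. As $\varepsilon\to0$ and $q\to\infty$, the function $D$ converges uniformly to the nondecreasing function $\max_r(\psi(r+d)-\psi(r))$. These two facts imply $D'\ge-o(1)$ on $[d_0,\infty)$. Consequently
$$\operatorname{Hess}\|\iota(x)-\iota(y)\|\ge-\kappa\alpha_0/3,\qquad\alpha_p(x)=\alpha_p(y)\qquad\text{when }d(x,y)\ge d_0. \tag{4.4}$$

**Step 5: finite dimension.** Spectral truncations of $\iota$ converge smoothly to $\iota$. Scale a truncation by a factor slightly below 1, and add a small Nash map into a fixed Euclidean space. By Nash's perturbation theorem, this gives arbitrarily close finite-dimensional embeddings that are exactly isometric for $|\cdot|$. Let $N_q$ ignore the added coordinates. Smooth $\|\cdot\|$ on the finite-dimensional space $V$ by averaging over linear maps near the identity.

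The original map $v\mapsto d\iota(v)$ embeds the unit tangent bundle of $\Sigma$ in the unit sphere of $\mathcal H$. Indeed, the function $d\iota(v)$ determines $v$, and it is not invariant under any nonzero local Killing field. The approximating submanifolds therefore have tubular neighborhoods of uniform size. Multiplying $\|\cdot\|$ by an even 0-homogeneous function, $C^2$-close to 1 and equal to 1 outside such a neighborhood, restores $\|d\iota(v)\|=|v|$.

The final norm satisfies $D^2(\frac12\|\cdot\|^2)\ge\frac\varepsilon2|\cdot|^2$. It is at most $(1+o(1))N_\infty+2\sqrt\varepsilon\,|\cdot|$, so its dual ball is close to $\mathcal P$ and (a) holds. The statements (4.3) and (4.4) persist with arbitrarily small errors, and (4.3) extends to a convex body $B$ slightly larger than the convex hull.

**Step 6: conclusion.** For $w=\iota(x)-b$ we have
$$\operatorname{Hess}_x\|w\|(\xi,\xi)=D^2\|\cdot\|_w(d\iota\,\xi)+\operatorname{Hess}p(\xi,\xi).$$
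If $\alpha_p\le\alpha_0$, then (b) follows from (a). If $\alpha_p>\alpha_0$ and $|w|\ge u_0$, it follows from (4.3).

In the remaining case, let $|\xi|=1$. Then $|p(d\iota\,\xi)|\le1-\alpha_0^2/2$, so the $\|\cdot\|$-distance from $d\iota\,\xi$ to $\mathbb Rw$ is at least $\alpha_0^2/4$. The first term on the right is then at least $c\varepsilon\alpha_0^4/u_0$, with $c$ independent of $q$ and of the truncation. It dominates the bounded second term if $u_0$ was chosen small. This proves (b).

The functions in the dual ball have uniformly bounded Hessians. So for $d(x,y)\le d_0$, the covector in (c) has $\alpha_p^2\le Cd_0\le\alpha_0^2/2$ at both points. Together with (4.4), this proves the last assertion of (c). If both values of $\alpha_p$ are at most $\alpha_0$, the Hessian bound follows from (a). Otherwise $d(x,y)>d_0$ and both values exceed $\alpha_0/2$, so it follows from (4.4). ∎

## 5. The filling

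Rescale $N$ so that it has constant curvature at most $-1$ and collars
$$dr^2+f_+(r)^2g_\Sigma,\qquad-r_1\le r\le3r_1 .$$
Here $r$ increases into $N$, $f_+(0)=1$, $f_+''\ge f_+$, and $a=f_+'(0)\in(0,1)$. The numbers $a$ and $r_1$ depend only on the collar width.

Choose $\kappa$ small in terms of $a$ and $r_1$, and apply Proposition 4.1. We may assume that $k=\dim V-2\ge3$. The normal bundle of $\iota(\Sigma)$ then has an orthonormal trivialization $\nu_x:\mathbb R^k\to V$.

We will join $N$ to a body in $\mathbb R\times V$ through a layer of thickness $O(\delta)$. We describe one boundary component. The remaining constants are chosen in the order
$$\varepsilon_0;\quad M_0,\Lambda;\quad w_1;\quad\ell;\quad\delta .$$

### 5.1. The Lagrangian

**The function $n$.** Interpolate slowly, in $\log|u|$, from $\frac12|u|^2$ near 0 to $\frac12\|u\|^2$ on $\{\|u\|\ge\varepsilon_0\}$. This gives a smooth even function $n$ on $V$ with $n(d\iota\,v)=\frac12|v|^2$ and $C^{-1}\le D^2n\le C$, uniformly in $\varepsilon_0$.

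For a unit vector $v\in T_x\Sigma$, write the second fundamental form of $\iota$ as $\mathrm{II}(v,v)=\nu_xz_v$. Define a quadratic form and a covector on $\mathbb R^k$ by
$$\bar g_v(z)=\min_XD^2n_{d\iota v}(d\iota X+\nu_xz),\qquad F_v=-\bar g_v(z_v,\cdot).$$
Let $p_v=dn_{d\iota v}$, and let $P$ annihilate $T_x\Sigma$. Apply Proposition 4.1(a) to $(p_v+tP)/\|p_v+tP\|$ and $\xi=v$. Letting $t\to0$ shows that $|P(\mathrm{II}(v,v))|$ is at most $\kappa$ times the norm of $P$ dual to $D^2n_{d\iota v}$. Equivalently,
$$\bar g_v^{-1}(F_v)\le\kappa^2. \tag{5.1}$$

**The transverse space.** On $T=\mathbb R\times\mathbb R^k$, with coordinates $Y=(\rho,z)$, put
$$g_T=d\rho^2+W(\rho)|dz|^2,\qquad W=w^2.$$
Let $\hat w$ be a fixed smooth nondecreasing function of $w$, equal to 1 for $w\le\frac12$ and to $w$ for $w\ge2$. We choose $w$ smooth, convex, nondecreasing and zero near $-\infty$, subject to two conditions.

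* On $\rho\ge-1$ we have $w=w_1\omega(\rho)$. Here $\omega$ is independent of $w_1$, satisfies $\omega,\omega',\omega''>0$, and equals $e^\rho$ for $\rho\ge0$.
* On $\rho\le-1$ we have
$$W''\ge\Lambda W'^2/\hat w^2 . \tag{5.2}$$

For example, take $w=\frac12w_1|\rho|^{-\lambda}$ on $\rho\le-1$, with $\lambda$ small, and round it off convexly to zero where it is very small. In the rounded part, (5.2) follows from $W''\ge W'^2/2W$.

Put $Z(\rho,z)=\chi(\rho)z$, where the cutoff $\chi$ is 1 for $\rho\le0$ and 0 for $\rho\ge1$. Take $\ell\ge10$ so large that $w=0$ on $\rho\le-\ell/4$.

**The warping function.** Let $f_-(r)=\cosh r+\frac a8\sinh r$. Smooth $\max(f_-,f_+)$ near $r=0$ by
$$f=f_-+\delta\,S\big((f_+-f_-)/\delta\big),$$
where $S$ is convex and equals $\max(0,\cdot)$ outside a bounded interval. Continue $f$ by $f_-$ to the left and by $f_+$ to the right. Then $f(\delta\rho)=1+\delta\Phi_0(\rho)+O(\delta^2)$, with $\Phi_0$ convex and $a/8\le\Phi_0'\le a$. We choose $S$ so that:

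* $f=f_-$ for $\rho\le-\ell$, and $\Phi_0'(\ell)\ge a/2$;
* $\Phi_0''\ge a/(100\ell)$ on $[-\ell/2,\ell]$, and $\Phi_0''\ge a/100$ on $[0,1]$.

We need a correction that depends on the direction. By (5.1), the nonnegative function
$$\mu_v(\rho)=-\tfrac12\chi(\rho)\,\partial_\rho\big[(\bar g_v+W|\cdot|^2)^{-1}(F_v)\big]$$
has integral at most $\kappa^2/2$. From $16\mu_v/a$ subtract a combination of two fixed bumps with the same mass and first moment, supported in $(-\ell/2,\ell/2)$ and of size $O(\kappa^2/a\ell)$. Integrating twice gives a smooth function $A(\rho,v)$, even in $v$ and supported in that interval. Since $\kappa\ll a$, the function $\Phi=\Phi_0+A(\cdot,v)$ satisfies
$$\tfrac a{16}\le\Phi'\le2a,\qquad\Phi''\ge\mu_v/\Phi',\qquad\Phi''\ge\tfrac a{200}\text{ on }[0,1],\qquad\Phi''>0\text{ on }[0,\ell]. \tag{5.3}$$
Extend $A$ evenly to all $v\in T\Sigma$, so that it is 0-homogeneous near $|v|=1$ and supported in $\frac12\le|v|\le2$, using a radial cutoff.

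**Definition.** On $\Sigma\times T$ put $r=\delta\rho$, $b=\iota(x)+\delta\nu_xZ(Y)$, and
$$L=\tfrac12\delta^2g_T(\dot Y)+\big(f(r)^2+2\delta A(\rho,\dot x)\big)\,n(\dot b). \tag{5.4}$$
On the domain defined below, for small $\delta$, this is even and strongly convex on the relevant bounded set of velocities. Its extremals of energy $\frac12$ are the geodesics of the Finsler metric $\min_{s>0}s\big(L(q,\dot q/s)+\frac12\big)$. We parametrize geodesics as these extremals.

For $\rho\le-\ell$, formula (5.4) reads
$$L=\tfrac12\dot r^2+f_-(r)^2n(\dot b), \tag{5.5}$$
and we use this formula for all $b\in V$. For $\rho\ge\ell/2$, it defines the Riemannian warped product $\delta^2g_T+f^2g_\Sigma$, whose base has constant curvature $-\delta^{-2}$. By the warped product formulas, its curvature is at most $-\frac12$ for small $\delta$.

### 5.2. Extension over $N$

Let $\tau$ be the Fermi coordinate along the axis $z=0$ of this base. Put $\mathsf c=\cosh(\mathrm{dist}/\delta)$, where dist is the distance to the axis. Then $r=\tau+\delta\log\mathsf c$. We only use the tube $\mathsf s:=\sqrt{\mathsf c^2-1}\le M_0$.

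On $r_1\le\tau\le2r_1$ change the warping function to
$$f_+(r)+\chi_1(\tau)D,\qquad D=\mathsf cf_+(\tau)-f_+(r).$$
Here $\chi_1$ rises from 0 to 1, with $|\chi_1'|+|\chi_1''|\le C\chi_1^{3/4}$.

We have $D,D_\tau,D_{\tau\tau}=O(\mathsf s^2)$, $D_{\mathsf c}=f_++O(\delta)$, and $D_{\mathsf{cc}}=O(\delta)$. Split a vector $X$ into components $X^\parallel$ along $\partial_\tau$ and $X^\perp$. Then
$$\operatorname{Hess}(\chi_1D)(X,X)\ge\frac{c\chi_1}{\delta^2}\big(|X^\perp|^2+\mathsf s^2|X^\parallel|^2\big)-C\chi_1^{3/4}\Big(\frac{\mathsf s}\delta|X^\parallel||X^\perp|+\mathsf s^2|X^\parallel|^2\Big)\ge-o(1)|X|^2 .$$
So the warping function stays strictly convex, and the curvature stays negative. The warping function also increases with $\mathsf c$, so the tube stays strictly convex.

For $\tau\ge2r_1$ the metric is $g_{\rm disc}+\mathsf c^2g_N$, where the disc has dimension $k$ and curvature $-\delta^{-2}$. This formula extends the metric over the rest of $N$, with negative curvature and strictly convex boundary.

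### 5.3. The domain

In the layer, use the *horn*
$$|z|\le h(\rho):=M_0\int_\rho^\infty\frac{d\rho}{\hat w}.$$
For $\rho\ge0$ this is exactly the tube above. In the region (5.5), replace $\delta|z|$ by a function of $b$ that agrees with it near $\iota(\Sigma)$, is smooth and positive elsewhere, and is constant outside a tubular neighborhood. The horn inequality then becomes vacuous for $r\le-C/M_0$.

Let $r_*<0$ be the minimum point of $f_-$. Write $B=\{\beta_B\le1\}$ with $\beta_B$ strongly convex. In the region (5.5) impose also
$$r\ge r_*-1,\qquad\beta_B(b)+\varepsilon'f_-(r)\le1, \tag{5.6}$$
where $\varepsilon'$ is so small that the second inequality is strict near $\iota(\Sigma)$.

Let $K$ be the resulting compact manifold, with corners rounded. Its part $\rho\le\ell$ is a domain in $\mathbb R\times V$ that retracts vertically to the convex slice $r=r_*$. Hence $K\simeq\widehat N$, and $K$ is Riemannian outside a compact subset of a parallelizable open set.

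### 5.4. Two limit models

Consider a sequence $\delta\to0$ and geodesics in $K$ with $|\rho(0)|\le\ell$. Use normal coordinates on $\Sigma$ centered at $x(0)$. Let $v$ be the vector dual to the momentum $L_{\dot x}$ at time 0, and put $p_0=dn_{d\iota v}$. The covector $p_0$ minimizes the Legendre transform of $n$ among covectors restricting to $v$ on the tangent plane. The energy equation therefore shows that $1-|v|^2$ is comparable to $\delta^2|\dot Y|^2$, up to $O(\delta)$. After passing to a subsequence there are two cases.

* **Case I:** $(1-|v|^2)/\delta\to\infty$. Put $\alpha=\sqrt{1-|v|^2}$.
* **Case II:** $(1-|v|^2)/\delta$ is bounded. Put $\alpha=\sqrt\delta$.

Substitute $t=\delta s/\alpha$ and $x=tv+\delta X$. Primes on $X,Y$ and their variations denote $d/ds$. Then
$$\dot b=d\iota\,v+\alpha\Big(d\iota X'+\nu\,DZ\,Y'+\frac\delta{\alpha^2}\,s\,\mathrm{II}(v,v)+o(1)\Big).$$
Consequently a subsequence of $\alpha^{-2}\big(L-p_0(\dot b)+\frac12|v|^2\big)$ converges smoothly on compact sets. In the limit, $X$ is a cyclic variable with momentum zero. Minimizing over $X'$ and dropping a total derivative gives
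$$\text{Model I:}\quad\tfrac12g_T(Y')+\mathcal R(DZ\,Y'),\quad\text{at energy }\tfrac12;$$
$$\text{Model II:}\quad\tfrac12(g_T+Z^*\bar g_v)(Y')+U(Y),\qquad U=\Phi(\rho)+F_v(Z).$$
Here $\mathcal R(0)=0$, $d\mathcal R_0=0$ and $C^{-1}\le D^2\mathcal R\le C$. The possible functions $\mathcal R$ form a compact family determined by $n$ and $\iota$. The rescaled geodesics converge to extremals of the model.

In the coordinates $(\rho,w_1z)$, the part $-1\le\rho\le1$ of the horn and its negatively curved metric $g_T$ do not depend on $w_1$. In these coordinates $Z=O(1/w_1)$, with all derivatives. Hence:

> **(P)** For $w_1$ large, on this part of the horn the two models are arbitrarily small perturbations of $\frac12g_T$ and $\frac12g_T+\Phi$.

In Model II it is the metric and the potential that are perturbed. By (5.3), the required size of $w_1$ does not depend on $\ell$.

### 5.5. Strict convexity of $\partial K$

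For $\rho\le0$ put $\bar z=\delta z$. Near the boundary of the horn, the Euler–Lagrange equations give
$$\ddot r\ge\frac{W'}{2\delta}|\dot{\bar z}|^2+c|\dot b|^2,\qquad|\ddot{\bar z}|\le\frac C{\hat w^2}\Big(\frac{W'}\delta|\dot r||\dot{\bar z}|+|\dot b|^2+|\dot b||\dot r|\Big),$$
with constants independent of $w$ for small $\delta$. Let $\Psi=|\bar z|-\delta h(r/\delta)$. If $\dot\Psi=0$, then $|\dot r|\le\hat w|\dot{\bar z}|/M_0$. Using $\hat w\hat w'\le CW'$, we get
$$\ddot\Psi\ge(M_0-C)\,\ddot r/\hat w>0$$
for $M_0$ large. The modification of $|\bar z|$ in §5.3 only adds $O(|\dot b|^2)$.

For $0\le\rho\le\ell$, the horn is a strictly convex tube in hyperbolic space, and $\nabla\rho$ points out of it. By (P), extremals of either model that are tangent to its boundary accelerate outward. By §5.4, so do the actual geodesics for small $\delta$. The same arguments show that throughout the layer
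$$\dot r=0\ \Longrightarrow\ \ddot r>0. \tag{5.7}$$

The bottom face in (5.6) is strictly convex because $f_-'<0$ there. For the side face, if $\|\dot b\|\ge\varepsilon_0$, then $\ddot b=-2(f_-'/f_-)\dot r\dot b$. The computation is then the same as for the second face in Proposition 2.2. If $\|\dot b\|\le\varepsilon_0$, the second derivative of the defining function is at least $c\varepsilon'-C\varepsilon_0$, which is positive for small $\varepsilon_0$.

## 6. Stability of the filling

In coordinates, the second variation of length along an extremal $q(t)$ of a Lagrangian $L$, at fixed energy, is
$$\int\min_\theta\Big[D^2L\,(J,\dot J-\theta\dot q)+2\theta\,L_qJ\Big]\,dt . \tag{6.1}$$
Here $D^2L$ is the Hessian quadratic form in position and velocity. To see this, put $s=1+\epsilon\theta$ in the formula for the Finsler metric. If the endpoints do not move linearly, one adds the boundary term pairing $L_{\dot q}$ with their acceleration.

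Fix a geodesic segment in $K$. An *excursion* is a component of its part in $\{\rho\le\ell\}$ that meets $\{\rho\le\ell/2\}$. An end of an excursion is a *zero end* if it is an end of the segment, and an *outer end* otherwise. Our goal is the following estimate.

**Proposition 6.1.** *For small $\delta$, on every excursion, every normal field that vanishes at the zero ends satisfies*
$$I(J)\ge-4\kappa\sum_{\rm outer\ ends}|J|^2 .$$

### 6.1. Positivity in the models

Consider a compact arc of a model extremal in the horn, with a variation field $\eta=(\sigma,\zeta)$. We allow three kinds of ends.

* At a *zero end*, $\eta=0$.
* At an *outer end*, $\rho=\ell$, the arc reaches $\rho\le\ell/2$, and the endpoint moves along a $g_T$-geodesic.
* At an *inner end*, $\rho=-\ell$ and the endpoint moves linearly. We allow at most one inner end, and only in Model I.

**Lemma 6.2.** *In Model I, suppose that the momentum annihilates $\eta$ along the arc. Then the second variation, for any choice of $\theta$, is at least $c\int(|\eta|^2+|\eta'|^2+\theta^2)$.*

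*In Model II, the second variation with $\theta=0$ is at least $c\int(|\eta|^2+|\eta'|^2)$ for every $\eta$.*

*Proof.* *Model I, on $\rho\le-1$.* The momentum $P=Wz'+d\mathcal R_{z'}$ is constant, $\rho''=\frac12W'|z'|^2$, and $\rho'^2+\hat w^2|z'|^2\asymp1$. Put $E=\eta'-\theta Y'$ and $|E|_*^2=E_\rho^2+\hat w^2|E_z|^2$. The integrand is
$$E_\rho^2+(W+D^2\mathcal R)(E_z)+2W'\sigma\,z'\!\cdot E_z+\tfrac12W''|z'|^2\sigma^2+\theta W'|z'|^2\sigma .$$
Differentiating the constraint $\rho'\sigma+P\cdot\zeta=0$ gives
$$\theta(\rho'^2+P\cdot z')=-\rho''\sigma-\rho'E_\rho-P\cdot E_z ,$$
so $|\theta|\le C(W'|z'|^2|\sigma|+|E|_*)$. The integrand is therefore at least
$$c|E|_*^2+\big(\tfrac12W''-CW'^2/\hat w^2\big)|z'|^2\sigma^2,$$
with $C$ independent of $w$. For $\Lambda$ large, (5.2) shows that it controls $|\eta'|^2+\theta^2$.

*Model I, on $\rho\ge-1$.* Here vary along $g_T$-geodesics. For the Lagrangian $\frac12g_T$ and a normal field, the integrand is
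$$|\nabla\eta|^2+\theta^2-\langle R(\eta,Y')Y',\eta\rangle,$$
which is positive definite. By (P), this persists for Model I with its constraint.

The two ways of varying differ by a boundary term at each crossing of $\rho=-1$. By the Christoffel symbols of $g_T$, the term added at an upward crossing is
$$\rho'ww'|\zeta|^2-2\frac{w'}w\,\sigma\,P\cdot\zeta=|\rho'|\Big(ww'|\zeta|^2+2\frac{w'}w\sigma^2\Big)\ge0 .$$
The same final expression results at a downward crossing. We now control $\eta'$ and $\theta$ everywhere. We also have either a zero end or control of $\eta$ on $\ell/2\le\rho\le\ell$. The Poincaré inequality gives the claim.

*Model II.* The second variation is
$$\int|\nabla\eta|^2-\langle R(\eta,Y')Y',\eta\rangle+\operatorname{Hess}U(\eta,\eta)$$
for the metric $g_T+Z^*\bar g_v$. On $\rho\le0$, diagonalize $\bar g_v$, with eigenvalues $\lambda_i$. The metric becomes $d\rho^2+\sum u_i^2dz_i^2$, where $u_i=\sqrt{\lambda_i+w^2}$ is convex and nondecreasing. So its curvature is nonpositive. Moreover,
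$$\operatorname{Hess}U(\eta,\eta)=\Phi''\sigma^2+\sum_i\Big(\Phi'u_iu_i'\zeta_i^2-2F_i\frac{u_i'}{u_i}\sigma\zeta_i\Big)\ge\Big(\Phi''-\frac{\mu_v}{\Phi'}\Big)\sigma^2\ge0,$$
because $\mu_v=\sum F_i^2u_i'/u_i^3$ there.

On $0\le\rho\le\ell$, the curvature is negative and $\operatorname{Hess}U>0$. This follows from (5.3), (P), and the identity $\operatorname{Hess}\rho=g_T-d\rho^2$ for $g_T$. Conclude as before. ∎

### 6.2. Proof of Proposition 6.1

It suffices to prove the estimate eventually along a subsequence of any sequence of excursions with $\delta\to0$.

**Decomposition.** Suppose that Case II occurs at some time. By (5.3) and (P), the model extremal leaves the horn or crosses $\rho=\ell$ in finite time, in both directions. The whole excursion then has bounded rescaled duration, and we call it a *passage*.

Otherwise only Case I occurs. No extremal of Model I stays in a compact part of the horn. Indeed, on $\rho\ge-1$ we have $\rho''>0$ whenever $\rho'=0$. On $\rho\le0$, the function $\rho$ is convex and $P\cdot z$ increases at a definite rate, unless $P=0$ and $|\rho'|=1$.

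Below $\rho=-\ell$ the model extremals are straight lines. Call a crossing of $\rho=-\ell$ *steep* if $|z'|\le2M_0|\rho'|$. A line that is not steep leaves the horn in finite time.

Cut the excursion at its steep crossings, and call these inner ends. By (5.7) and the form of (5.5), we obtain at most two *passages* of bounded rescaled duration, and at most one *inner segment*, on which $L$ is given by (5.5). Each passage has at most one inner end.

At outer and inner ends, let $x$ move along a geodesic of $\Sigma$, and let $Y$ move as in §6.1.

**A passage.** Write $J=(\xi,\eta)$, where now $\eta=(\sigma,\zeta)$ is the variation of $y=\delta Y$. Subtract from $L$ the total derivative of $p_0(\delta\nu_xZ)$.

In Case I, add a tangential field to $J$ so that $L_{\dot y}\eta=0$ on each passage. This is possible because $L_{\dot y}\dot y\asymp\alpha^2$, and it does not change the index form of length. In Case II, leave $J$ normal. There $L$ is 2-homogeneous near the geodesic, so the minimizing $\theta$ in (6.1) is zero.

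With $\theta$ the minimizer, put
$$\mathcal N=|\dot\xi-\theta\dot x|+|\dot\eta|+\alpha|\theta|+\frac\alpha\delta|\eta|,\qquad\mathcal E=\int\mathcal N^2\,dt .$$
The terms of (6.1) without an undifferentiated $\xi$ form a quadratic form in these four quantities. By §5.4, its coefficients converge to those of the limit Lagrangian before $X'$ is eliminated. Completing the square in $\dot\xi-\theta\dot x$ leaves the form of the model. The constraint converges in $C^1$. By Lemma 6.2, these terms and their boundary terms contribute at least $c\mathcal E$.

The remaining terms are $O(|\xi|^2+|\xi|\mathcal N)$. Indeed, in normal coordinates $L_x=O(\alpha)$ and $L_{xy}=O(\alpha/\delta)$, and the other second derivatives involving $x$ are bounded. The passage lasts $O(\delta/\alpha)$. Its second variation is therefore at least
$$c\mathcal E-C\sup\Big(\frac\delta\alpha|\xi|^2+|\xi||\eta|\Big), \tag{6.2}$$
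where the last term also covers the subtracted derivative and the endpoint conventions. The one-dimensional Sobolev inequality gives
$$\sup|\eta|^2\le C(\delta/\alpha)\mathcal E. \tag{6.3}$$
Also, the momentum $L_{\dot x}$ equals $v+O(\delta)$ throughout the passage.

The index form corresponds to moving an outer end along a geodesic of the warped metric. It exceeds our second variation, at each outer end, by
$$ff'|\dot r|\,|\xi|^2+O(|\xi||\eta|). \tag{6.4}$$

**Case II.** Here $|\dot\xi|\le\mathcal N$. So $\sup|\xi|^2\le2|\xi_{\rm end}|^2+C\sqrt\delta\,\mathcal E$, for either end. By (6.2)–(6.4), $I(J)\ge-o(1)\sum_{\rm outer}|J|^2$, as required.

**Case I.** For each passage put $m(\xi)=\alpha|\xi|^2+|\xi\wedge v|^2$. Since $\dot x=v+O(\alpha)$, we have $|\dot\xi|\le C\mathcal N/\alpha$ and $|\dot\xi\wedge v|\le C\mathcal N$. Hence
$$m\big(\xi(t)-\xi(t')\big)\le C(\delta/\alpha^2)\,\mathcal E=o(\mathcal E). \tag{6.5}$$
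Call a term *negligible* if it is $o(\mathcal E+m(\xi))$, summed over the passages. By (6.5), it does not matter where in the passage $\xi$ is evaluated. By (6.3), the terms $|\eta|^2$, $|\xi||\eta|$ and $(\delta/\alpha)|\xi|^2$ are negligible.

A hyperbolic geodesic that reaches $\rho=\ell/2$ has $|\rho'|\ge\sqrt{1-e^{-\ell}}$ at $\rho=\ell$. So (6.4) gives a gain of at least
$$\tfrac a3\,\alpha|\xi|^2 \tag{6.6}$$
at each outer end, up to negligible terms.

We claim that the inner segment contributes at least
$$-\sum_{\rm inner\ ends}\Big(\tfrac a8\,\alpha|\xi|^2+2\kappa\,m(\xi)\Big), \tag{6.7}$$
again up to negligible terms.

On this segment the momentum $p=f_-^2\,dn_{\dot b}$ is constant. If there is an inner end, then $\|p\|\le1$. At that end $\nabla p=v+O(\delta)$, so $m_p=(1+o(1))m$.

Let $\beta$ be the variation of $b$. At an inner end, $\beta=d\iota\,\xi+O(|\eta|+\delta|\xi|)$. Up to negligible terms, the second variation is
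$$I_{\rm aff}+[\operatorname{Hess}p(\xi,\xi)],$$
where $I_{\rm aff}$ is (6.1) in the coordinates $(r,b)$, and brackets denote the final value minus the initial value.

*Nearly vertical segments.* Suppose that $\|\dot b\|\le\varepsilon_0$ somewhere. Then $\|p\|\le C\varepsilon_0$ and $|\dot r|\approx1$ throughout. Subtracting a tangential field makes $\sigma\equiv0$, and then the integrand is nonnegative. This changes $I_{\rm aff}$ by negligible boundary terms $O(|\sigma||J|)$. Also $|\operatorname{Hess}p|\le C\varepsilon_0$ and $\alpha\approx1$. So (6.7) holds for small $\varepsilon_0$.

*Other segments.* Now $n=\frac12\|\cdot\|^2$ along the segment, and $b$ moves along a line with unit direction $e$. Write $\beta=\lambda e+\beta^\perp$ with $p(\beta^\perp)=0$. The form $I_{\rm aff}$ splits into two parts.

The first part is the second variation in the hyperbolic plane $dr^2+f_-^2d\lambda^2$. It equals a nonnegative index form plus $-f_-f_-'|\dot r|\lambda^2+O(|\sigma\lambda|)$ at each inner end. There $|\dot r|\le(1+o(1))\alpha$ and $|\lambda|\le\|\beta\|$. This accounts for the first term in (6.7).

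The second part is $\int f_-^2\,D^2n_e(\dot\beta^\perp)$. Since $\|[b]\|=\|p\|\int f_-^{-2}$, the Cauchy–Schwarz inequality bounds it below by $\|p\|\,D^2\|\cdot\|_{[b]}([\beta])$. It remains to show that, up to negligible terms,
$$\|p\|\,D^2\|\cdot\|_{[b]}([\beta])+[\operatorname{Hess}p(\xi,\xi)]\ge-2\kappa\sum m_p(\xi). \tag{6.8}$$

If $\alpha_p\le\alpha_0$ at every inner end, this follows from Proposition 4.1(a) and convexity of the norm. Otherwise put $\hat p=p/\|p\|$, and note that $\|p\|m_{\hat p}\le2m_p$. There are two possibilities.

* *One inner end.* The other end is a zero end, and its $b$-coordinate lies in $B$. If $\|[b]\|$ is very small, lengthen $[b]$ to a small fixed length by moving that end within $B$. This only decreases the left side of (6.8). Now Proposition 4.1(b) and continuity give (6.8). The error is $o(1)|\xi|^2+O(|\eta||J|)$, which is negligible because $\alpha$ is bounded below.
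* *Two inner ends.* At the end where $\alpha_p>\alpha_0$, steepness bounds $|\dot r|$ below. The segment has to turn around, so $\|[b]\|$ is bounded below. By the last assertion of Proposition 4.1(c), $\alpha$ is bounded below at both ends. The first assertion and continuity give (6.8).

This proves (6.7). Use (6.5) to transfer the losses in (6.7) to the other ends of the passages. At a zero end they vanish. Adding (6.2), (6.6) and (6.7), and using $\kappa\ll a$, we obtain
$$I(J)\ge\sum_{\rm outer\ ends}\Big(\tfrac a{10}\alpha|\xi|^2-3\kappa|\xi\wedge v|^2\Big).$$
At an outer end $v=\dot x+O(\delta)$, and $\xi\wedge\dot x$ is unaffected by the tangential field we added. So $|\xi\wedge v|\le(1+o(1))|J|+O(\delta|\xi|)$ for the original normal field $J$. This proves Proposition 6.1. ∎

### 6.3. Proof of Theorem 2

Fix a small $\delta$. Let $J$ be a normal field that vanishes at the ends of a geodesic segment in $K$. Let $I_{\rm ext}$ be its index form outside the excursions, where the curvature is negative.

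Beyond an outer end, the geodesic either ends or spends time $r_1/2$ in curvature at most $-\frac12$. These intervals are disjoint for distinct outer ends. Hence $I_{\rm ext}\ge c_1\sum_{\rm outer}|J|^2$, where $c_1$ depends only on $r_1$. We may assume that $8\kappa<c_1$. Proposition 6.1 then gives
$$I(J)\ge\tfrac12I_{\rm ext}(J)\ge c\int_{\rm ext}|J|^2 . \tag{6.9}$$

Shrink $K$ slightly, keeping its boundary strictly convex. Every geodesic segment in the smaller manifold extends in the original one, so by (6.9) it has no conjugate points. The decomposition in §6.2 shows that excursions have bounded length. By compactness, (1.1), and hence (2.1), holds uniformly on them. Therefore
$$I(J)\ge c\int_{\rm excursions}|J|^2-C\,I_{\rm ext}(J).$$
A convex combination of this inequality and (6.9) proves (1.1). Together with §5.3 and §5.5, this proves Theorem 2. ∎

## 7. Proof of Theorem 1

Take the collar width from Proposition 3.1, the corresponding $R_0$ from Theorem 2, and then $N$ from Proposition 3.1. Theorem 2 gives a stable Finsler manifold $K$ with $\pi_1K=\Gamma$.

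Proposition 2.2 gives a stable Riemannian metric on $K\times D^m$ for some $m\ge3$. The boundary of this manifold is connected and has fundamental group $\Gamma$, whose Whitehead group vanishes.

By Proposition 2.3, $\Gamma$ embeds in the fundamental group of a closed manifold $M$ with Anosov geodesic flow. The subgroup $\Delta<\Gamma$ has the required property. So do its nontrivial consequences for finite covers: a finite cover of the complex $X$ in Section 3 has the same links, so the obstruction applies to every finite-index subgroup of $\Delta$, and these subgroups are infinite. ∎
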